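\documentclass[11pt,a4paper,oneside]{amsart}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage[bookmarks=false,hidelinks]{hyperref}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dv}{div}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Zhat}{\widehat{\mathbb{Z}}}
\newcommand{\Vt}{V_{\mathrm{tors}}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

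\begin{document}

\title{Maximal torsion cosets in tori of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mart\'inez proved that a subvariety of $\Gm^n$ defined in degree $\delta$ has at most $\exp(O(n^3))\,\delta^n$ maximal torsion cosets. We lower this to $\exp(O(n^2))\,\delta^n$. For every fixed $\delta$ we obtain $\exp(O(n\log n))$, which is the true order of growth.

We also show that a linear equation in $n$ unknowns has at most $n^{(1+o(1))n}$ non-degenerate solutions in roots of unity. This exponent is optimal, and it replaces Evertse's bound $(n+1)^{3(n+1)^2}$.
\end{abstract}

\maketitle

\section{Introduction}

Let $V$ be a proper subvariety of the torus $\Gm^n=(\CC^\times)^n$. A \emph{torsion coset} is a translate of a subtorus by a point of finite order. By a theorem of Laurent \cite{Lau84}, only finitely many torsion cosets are maximal among those contained in $V$. We write $\Vt^j$ for the union of the maximal ones of dimension $j$, and we call the points of $\Vt^0$ the \emph{isolated torsion points} of $V$.

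This article is about how the number of these cosets grows with $n$. Suppose that $V$ is defined by polynomials of degree at most $\delta\ge1$. Bombieri and Zannier \cite{BZ95} found a bound depending only on $n$ and $\delta$. Explicit bounds are due to Schmidt \cite{Sch96} and to Aliev and Smyth \cite{AS12}, and for curves to Ruppert \cite{Rup93} and to Beukers and Smyth \cite{BS02}. Amoroso and Viada \cite{AV09} reached the right order in $\delta$ up to a power of $\log\delta$. Mart\'inez \cite[Theorem 1.3]{Mar19} removed the logarithm: if $\dim V=d$, then
\begin{equation}\label{EQmar}
\deg(\Vt^j)\le\big((2n-1)(n-1)(2^{2n}+2^{n+1}-2)\big)^{d(n-j)}\,\delta^{n-j}.
\end{equation}
From this he deduced conjectures of Ruppert and of Aliev and Smyth.

Let $N(n,\delta)$ be the largest number of isolated torsion points that such a $V$ can have. Inequality \eqref{EQmar} and an example from the same paper give
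\[
n!\,\delta^n\le N(n,\delta)\le \exp(O(n^3))\,\delta^n .
\]

The case $\delta=1$ is older. The number $N(n,1)$ is the maximum, over all $a_1,\dots,a_n\in\CC^\times$, of the number of solutions of
\begin{equation}\label{EQlin}
a_1\zeta_1+\dots+a_n\zeta_n=1
\end{equation}
in roots of unity that are \emph{non-degenerate}, in the sense that no non-empty subsum on the left vanishes. Evertse \cite{Eve99} proved that $N(n,1)\le(n+1)^{3(n+1)^2}$. For rational coefficients, the work of Conway and Jones \cite{CJ76} leads to the bound $\exp(O(n^{3/2}\sqrt{\log n}))$. We know of no later improvement in the order of growth of these bounds or of \eqref{EQmar}.

\medskip

Our first main result saves a factor $n$ in the logarithm of the constant in \eqref{EQmar}.

\begin{theorem}\label{A}
Let $V\subsetneq\Gm^n$ have dimension $d$ and be defined by polynomials of degree at most $\delta$. Then, for $0\le j\le d$,
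\[
\deg(\Vt^j)\le\binom nj\,12^{(n-j)(d-j)}\,\delta^{n-j}.
\]
\end{theorem}

Let $\Delta\subset\mathbb R^n$ be a lattice polytope of dimension $n$. For $W$ of pure dimension $j$, let $\deg_\Delta(W)$ be the number of common zeros on $W$ of $j$ general Laurent polynomials supported in $\Delta$.

\begin{corollary}\label{Acor}
If $V\subsetneq\Gm^n$ has dimension $d$ and is defined by Laurent polynomials supported in $\Delta$, then, for $0\le j\le d$,
\[
\deg_\Delta(\Vt^j)\le\binom nj\,12^{(n-j)(d-j)}\,n^n\,n!\,\vol_n(\Delta).
\]
\end{corollary}

Thus the conjectures of Ruppert and of Aliev and Smyth hold with constants $\exp(O(n^2))$. Our second main result is much stronger when $n$ is large compared with $\log\delta$.

\begin{theorem}\label{B}
For all $n,\delta\ge1$ we have
\[
N(n,\delta)\le(2n\delta)^{65\,n\log(2\min(n,\delta))}.
\]
\end{theorem}

Hence $\log N(n,\delta)$ has order exactly $n\log n$ for each fixed $\delta$. Uniformly in $n\ge2$ and $\delta$, it is within a factor $O(\log(2\min(n,\delta)))$ of $\log(n!\,\delta^n)$. Cosets of positive dimension are also covered, because $\deg(\Vt^j)\le\binom njN(n-j,\delta)$ by Lemma \ref{slice}.

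For linear equations we find the exact exponent.

\begin{theorem}\label{C}
There is an absolute constant $C$ such that
\[
n!\le N(n,1)\le(Cn\log 2n)^n .
\]
In particular, the maximal number of non-degenerate solutions of \eqref{EQlin} is $n^{(1+o(1))n}$.
\end{theorem}

The same method applies to sparse polynomials of any degree.

\begin{theorem}\label{D}
There is an absolute constant $C$ with the following property. If $V\subsetneq\Gm^n$ is defined by polynomials of degree at most $\delta$ that involve $t\ge2$ monomials in all, then $V$ has at most $(Ct^3\log t)^n\delta^n$ isolated torsion points.
\end{theorem}

These results suggest that $N(n,\delta)\le(Cn\delta)^n$, which would match the lower bound up to the value of $C$. We do not prove this. Theorem \ref{C} gives it for $\delta=1$ up to a factor $(\log 2n)^n$. The weaker bound $n^{O(n)}\delta^n$ follows from Theorem \ref{B} when $\delta$ is bounded, and from Theorem \ref{D} when $t\le n^{O(1)}$. For dense polynomials of large degree we leave it open.

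\medskip

For Theorem \ref{A} we keep two ingredients of \cite{Mar19}: the Galois argument of Beukers and Smyth, and the descent of Amoroso and Viada. However, we descend through log canonical centres instead of irreducible components, and we use multiplier ideals instead of Hilbert functions. Each step then multiplies the degree by $3$, where it was multiplied by more than $4^n$. This is done in Sections \ref{S3} and \ref{S4}.

The other three theorems need many Galois conjugates of a torsion point $\omega$ at once. The powers $\omega^k$ with $k$ small need not be conjugates of $\omega$, since its order may be divisible by every small prime. We therefore attach to $\omega$ a pair $(x,y)$ of torsion points such that $x^ay^b$ is conjugate to $\omega$ for many small $(a,b)$, chosen independently of $\omega$. In Section \ref{S5} we bound the number of the resulting equations that can vanish on a variety of given dimension. In Section \ref{S6} we conclude by B\'ezout's theorem.

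\section{Preliminaries}

\subsection{Torsion points}
Varieties are defined over $\CC$, and degrees are taken in $\PP^n$ unless otherwise stated. We write $Z(f)$ for the zero set of $f$ in $\Gm^n$, and $[2]$ for the squaring map.

The group $\Aut(\CC)$ acts on points through their coordinates and on polynomials through their coefficients. This action preserves dimensions and degrees. It commutes with homomorphisms of tori and maps each algebraic subgroup onto itself. So if $\omega$ is an isolated torsion point of $V$, then $\sigma(\omega)$ is one of $\sigma(V)$. For each $u\in\Zhat^\times=\prod_p\ZZ_p^\times$ we fix $\sigma_u\in\Aut(\CC)$ with $\sigma_u(\zeta)=\zeta^u$ for all roots of unity $\zeta$.

The torsion points form a countable set. Hence a very general linear combination $f$ of the equations of $V$ vanishes at no torsion point outside $V$. Then $V$ and $Z(f)$ contain the same torsion cosets. In Theorems \ref{B}, \ref{C} and \ref{D} we may thus assume that $V=Z(f)$.

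Consider $f=\sum_{i=0}^nc_ix_i$ with $x_0=1$, and a torsion point $\omega\in Z(f)$. Then $\omega$ is isolated if and only if no non-empty proper subsum of $\sum c_i\omega_i$ vanishes. Indeed, a vanishing subsum or its complement omits the index $0$, and we can scale the coordinates that it involves. Conversely, if $\omega H\subset Z(f)$ for a non-trivial subtorus $H$, then the subsum over the $i$ with $x_i|_H=1$ vanishes, by independence of characters. This justifies the description of $N(n,1)$ given above.

The next lemma reduces everything to isolated points.

\begin{lemma}\label{slice}
Let $V$, $d$, $\delta$ and $j$ be as in Theorem \ref{A}. Suppose that every subvariety of $\Gm^{n-j}$ of dimension at most $d-j$, defined in degree at most $\delta$, has at most $M$ isolated torsion points. Then $\deg(\Vt^j)\le\binom njM$.
\end{lemma}

\begin{proof}
We may assume that $j\ge1$. Let $B=\omega H$ be a component of $\Vt^j$. Identify $H$ with $\Gm^j$, and let $a_1,\dots,a_n\in\ZZ^j$ be the exponents of the coordinate functions. For $J\subset\{1,\dots,n\}$ with $|J|=j$, put $d_J(B)=|\det(a_i)_{i\in J}|$. The polytope $\conv(0,a_1,\dots,a_n)$ is covered by the simplices $\conv(0,(a_i)_{i\in J})$, so
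\[
\deg(B)=j!\,\vol_j(\conv(0,a_1,\dots,a_n))\le\sum_Jd_J(B).
\]

Fix $J$, and let $\pi_J:\Gm^n\to\Gm^j$ be the corresponding projection. Torsion points are dense in $\Gm^j$. So we can choose one, $\xi$, such that $V_\xi=V\cap\pi_J^{-1}(\xi)$ has dimension at most $d-j$, and $\xi\notin\pi_J(B\cap B')$ whenever $B$ is a component of $\Vt^j$ and $B'$ is another maximal torsion coset of $V$.

If $d_J(B)\ne0$, then $B\cap V_\xi$ consists of $d_J(B)$ torsion points. They lie on no other maximal torsion coset of $V$, so they are isolated torsion points of $V_\xi$. Hence $\sum_Bd_J(B)\le M$, and we sum over $J$.
\end{proof}

\subsection{Counting by B\'ezout's theorem}

\begin{lemma}\label{bez1}
Let $S\subset\Gm^n$ be a set and let $\theta_1,\dots,\theta_n\ge1$. Suppose that for every irreducible $U$ of dimension $e\ge1$ that meets $S$, some polynomial of degree at most $\theta_e$ vanishes on $S\cap U$ but not on $U$. Then $|S|\le\theta_1\cdots\theta_n$.
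\end{lemma}

\begin{proof}
B\'ezout's theorem and induction on $e$ give $|S\cap U|\le\theta_1\cdots\theta_e\deg(U)$.
\end{proof}

\begin{lemma}\label{bez2}
Let $S$ be a set of points $(x,y)\in\Gm^n\times\Gm^t$ with pairwise distinct $x$, and let $K_1\ge\dots\ge K_n\ge1$ be integers. Suppose that for every irreducible $Z$ that meets $S$ and whose projection to $\Gm^n$ has dimension $d\ge1$, some polynomial of degree at most $K_d$ in $x$ and at most $1$ in $y$ vanishes on $S$ but not on $Z$. Then
\[
|S|\le\binom{n+t}{n}K_1\cdots K_n .
\]
\end{lemma}

\begin{proof}
Let $h_1,h_2$ be the hyperplane classes of $\PP^n\times\PP^t$. For $Z$ irreducible of dimension $e$, put $\deg_i(Z)=\overline Z\cdot h_1^ih_2^{e-i}$ and
\[
\Phi(Z)=\sum_{i=0}^{\min(e,n)}\binom ei K_1\cdots K_i\deg_i(Z)\ge1 .
\]
We prove that $|S\cap Z|\le\Phi(Z)$ by induction on $e$. The lemma is the case $Z=\Gm^n\times\Gm^t$.

We may assume that $Z$ meets $S$. If $d=0$, then $|S\cap Z|=1$. Otherwise cut $Z$ by the given polynomial. The components $Z'$ of the intersection satisfy
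\[
\sum_{Z'}\deg_i(Z')\le K_d\deg_{i+1}(Z)+\deg_i(Z).
\]
Here $\deg_{i+1}(Z)=0$ unless $i+1\le d$, and in that case $K_d\le K_{i+1}$. Pascal's rule now gives $\sum_{Z'}\Phi(Z')\le\Phi(Z)$.
\end{proof}

\subsection{Log canonical centres}
Let $\Theta$ be an effective $\QQ$-divisor on $\PP^n$. A prime divisor $E$ on a smooth birational model $Y\to\PP^n$ has \emph{log discrepancy}
\[
A_\Theta(E)=1+\ord_E(K_{Y/\PP^n})-\ord_E(\Theta).
\]
Let $W\subset\Gm^n$ be irreducible. We say that $\Theta$ is \emph{lc at $W$} if $A_\Theta(E)\ge0$ for every $E$ whose image contains $W$. It is \emph{klt at $W$} if all these inequalities are strict. Both conditions can be tested on a single log resolution. We call $W$ a \emph{centre} of $\Theta$ if $\Theta$ is lc at $W$ and $A_\Theta(E)=0$ for some $E$ with image $\overline W$. By convention, $\Gm^n$ is a centre of every $\Theta$.

We use two standard facts.

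\begin{theorem}\label{facts}
Let $\Theta$ be an effective $\QQ$-divisor on $\PP^n$.
\begin{itemize}
\item[(a)] If $W$ is a component of the intersection of two centres of $\Theta$, and $\Theta$ is lc at $W$, then $W$ is a centre of $\Theta$.
\item[(b)] Let $m$ be an integer with $\deg\Theta<m+1$. If $\Theta$ is klt at $W_1$ and not klt at $W_2$, then some polynomial of degree at most $m$ vanishes on $W_2$ but not on $W_1$.
\end{itemize}
\end{theorem}

\begin{proof}
Part (a) is \cite[Proposition 1.5]{Kaw97}, applied on the open set where the pair is log canonical. For (b), the multiplier ideal $\mathcal J(\Theta)$ defines the locus where $\Theta$ is not klt, and $\mathcal J(\Theta)\otimes\mathcal O(m)$ is globally generated by \cite[Proposition 9.4.26]{Laz04}.
\end{proof}

The following way of cutting down a centre is familiar from work on Fujita's conjecture \cite{AnS95,Kaw97}.

\begin{lemma}\label{cut}
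Let $U\subset W$ be irreducible, with $\Theta$ lc at $U$ and $W$ a centre of $\Theta$. Let $g$ be a polynomial that vanishes on $U$ but not on $W$. Then there is an effective $\QQ$-divisor $\Theta'$ of degree at most $\deg\Theta+\deg g$ which is lc at $U$ and has a centre $W'$ with $U\subset W'\subsetneq W$.
\end{lemma}

\begin{proof}
On a log resolution of $\Theta+\dv(g)$, consider the divisors $E$ whose image contains $U$ and such that $\ord_E(g)>0$. Let $c$ be the least value of $A_\Theta(E)/\ord_E(g)$. It is rational, and $0\le c\le1$ because some component of $\dv(g)$ contains $U$.

The divisor $\Theta'=\Theta+c\dv(g)$ is lc at $U$. An $E$ attaining the minimum gives a centre $W_1$ of $\Theta'$ with $U\subset W_1\subset Z(g)$. Since $W\not\subset Z(g)$, the variety $W$ is also a centre of $\Theta'$. By Theorem \ref{facts}(a), we can take for $W'$ a component of $W\cap W_1$ that contains $U$.
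\end{proof}

The key point is that a centre can be told apart from any other variety in low degree.

\begin{lemma}\label{sep}
Let $W$ be a centre of $\Theta$, and let $m\ge\deg\Theta$ be an integer. Let $W'\not\subset W$ be irreducible. Then some polynomial of degree at most $m$ vanishes identically on exactly one of $W$ and $W'$.
\end{lemma}

\begin{proof}
Suppose that $\Theta$ is not lc at $W'$. For small rational $\varepsilon>0$, the divisor $(1-\varepsilon)\Theta$ is klt at $W$ and not at $W'$, so Theorem \ref{facts}(b) applies.

Suppose now that $\Theta$ is lc at $W'$. Take a hypersurface $D$, of any degree, that contains $W$ but not $W'$, and a rational number $0<\eta<1/\deg D$. The divisor $(1-\varepsilon)\Theta+\eta D$ has degree less than $m+1$ and is klt at $W'$. Let $E$ have image $\overline W$ and $A_\Theta(E)=0$. Its new log discrepancy is $\varepsilon\ord_E(\Theta)-\eta\ord_E(D)$, which is negative for small $\varepsilon$. Again Theorem \ref{facts}(b) applies.
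\end{proof}

\section{Interpolation on a centre}\label{S3}

Lemma \ref{sep} does not say on which of the two varieties the polynomial vanishes. We therefore need a two-sided form of \cite[Lemma 1]{BS02} and \cite[Proposition 3.2]{Mar19}.

A \emph{twisted map} of exponent $a\in\{1,2\}$ is a map $\phi(x)=\xi\,\sigma(x)^a$, with $\xi\in\Gm^n$ and $\sigma\in\Aut(\CC)$. It sends an irreducible subvariety onto an irreducible subvariety of the same dimension.

\begin{lemma}\label{galois}
Let $W\subset\Gm^n$ be irreducible and not a torsion coset. There is a family of twisted maps $\phi$ with $\phi(W)\ne W$, whose exponents add up to at most $3\cdot4^n$, such that each torsion point of $W$ lies in $\phi(W)\cap\phi^{-1}(W)$ for some $\phi$ in the family.
\end{lemma}

\begin{proof}
If some $\sigma\in\Aut(\CC)$ fixes all roots of unity and moves $W$, the single map $\phi=\sigma$ suffices. So assume that $W$ is defined over a cyclotomic field.

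For $j\ge1$, let $F_j$ be the field generated by the roots of unity whose order is not divisible by $2^{j+1}$. For $j\ge2$, let $\tau_j=\sigma_u$, where $u$ is $1+2^{j-1}$ at the prime $2$ and $1$ at all other primes. Then $\tau_j$ induces the generator of $\Gal(F_j/F_{j-1})$. It changes the sign of each root of unity in $F_j\setminus F_{j-1}$.

Let $j\ge1$ be minimal such that some torsion translate of $W$ is defined over $F_j$. The statement is invariant under torsion translations, so we assume that $W$ itself is defined over $F_j$. Let $\Sigma=\Stab(W)=\{\xi\mid\xi W=W\}$, and let $\pi:\Gm^n\to\Gm^r$ be a surjective homomorphism with kernel $\Sigma$. Then $W_0=\pi(W)$ is defined over $F_j$, it has trivial stabilizer, and $W=\pi^{-1}(W_0)$. For each $\eta\in\{\pm1\}^r$ fix a preimage $\tilde\eta$ under $\pi$.

Let $\omega\in W$ be a torsion point and put $\omega_0=\pi(\omega)$. Let $i\ge1$ be minimal such that $\omega_0$ is defined over $F_i$. There are three cases.

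\smallskip
1.\quad Suppose that $i>j$. Then $\tau_i(\omega_0)=\eta\omega_0$ for some $\eta\in\{\pm1\}^r$ other than $1$, and $\tau_i(W_0)=W_0$. Hence $\eta^{\pm1}\omega_0\in W_0$. We take $\phi(x)=\tilde\eta x$, which moves $W$ because $\tilde\eta\notin\Sigma$.

\smallskip
2.\quad Suppose that $i\le j$ and $j\ge2$. Then $\omega_0=\eta\,\tau_j(\omega_0)$ for some $\eta\in\{\pm1\}^r$. We take $\phi(x)=\tilde\eta\,\tau_j(x)$. This bijection preserves $\omega\Sigma\subset W$, so $\omega\in\phi(W)\cap\phi^{-1}(W)$.

The translate $\omega^{-1}W=\pi^{-1}(\omega_0^{-1}W_0)$ is defined over $F_j$. If we had $\phi(W)=W$, then
\[
\tau_j(\omega^{-1}W)=\phi(\omega)^{-1}\phi(W)=\omega^{-1}W .
\]
So this translate would be defined over $F_{j-1}$, against the choice of $j$.

\smallskip
3.\quad Suppose that $i=j=1$. Write $\omega=\xi\omega'$, where $\omega'$ has odd order and the order of $\xi$ is a power of $2$. Then $\xi\in[2]^{-1}\Sigma$. Fix representatives of $[2]^{-1}\Sigma$ modulo $[2]\Sigma$. Their number is $2^r[\Sigma:[2]\Sigma]\le4^n$. Let $\xi_1=\xi s^2$, with $s\in\Sigma$, be the representative of $\xi$.

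Let $\sigma=\sigma_u$, where $u$ is $1$ at the prime $2$ and $1/2$ at all other primes. We take $\phi(x)=\xi_1^{-1}\sigma(x)^2$. Then $\phi(\omega)=s^{-2}\omega\in W$ and $\omega=\phi(\sigma^{-1}(s)\,\omega)\in\phi(W)$.

Since $\sigma(W_0)$ has trivial stabilizer, $[2]$ maps it birationally onto its image. So this image has degree $2^{\dim W_0}\deg(W_0)$. If we had $\phi(W)=W$, the image would be a translate of $W_0$. This forces $\dim W_0=0$, and then $W=\omega\Sigma$ would be a torsion coset.

\smallskip
Each of cases 1 and 2 uses at most $2^n$ maps of exponent $1$. Case 3 uses at most $4^n$ maps of exponent $2$. Cases 2 and 3 do not occur for the same $W$, so the exponents add up to at most $2^n+2\cdot4^n$.
\end{proof}

\begin{proposition}\label{interp}
Let $W$ be a centre of $\Theta$ that is not a torsion coset, and let $m\ge\deg\Theta$ be an integer. Then there are polynomials $g_1,\dots,g_s$ of degree at most $2m$, none vanishing identically on $W$, whose product has degree at most $3\cdot4^nm$ and vanishes at every torsion point of $W$.
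\end{proposition}

\begin{proof}
Let $\phi(x)=\xi\sigma(x)^a$ belong to the family of Lemma \ref{galois}. Apply Lemma \ref{sep} to $W$ and $\phi(W)$, and let $g$ be the polynomial obtained. If $g$ vanishes on $\phi(W)$, put $g_\phi=g$. If $g$ vanishes on $W$, put $g_\phi(x)=\sigma^{-1}(g(\phi(x)))$, which is a polynomial vanishing on $\phi^{-1}(W)$. In both cases $g_\phi$ has degree at most $am$, and it vanishes on $\phi(W)\cap\phi^{-1}(W)$ but not on $W$. The polynomials $g_\phi$ have the required properties.
\end{proof}

\section{Induction on centres}\label{S4}

The next theorem is modelled on \cite[Theorem 2.2]{AV09}. Only one factor $g_l$ is used at each step of the descent, so the large degree of the product is paid only once.

\begin{theorem}\label{descent}
Let $V\subsetneq\Gm^n$ be defined by polynomials of degree at most $\delta$. Let $U\subset V$ be irreducible of codimension $k<n$ in $\Gm^n$, and suppose that $U$ contains an isolated torsion point of $V$. Then some polynomial of degree at most $4^n3^k\delta$ vanishes at all torsion points of $U$ but not on $U$.
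\end{theorem}

\begin{proof}
Assume that there is no such polynomial. For $i=0,\dots,k+1$ we construct a divisor $\Theta_i$, lc at $U$, with a centre $W_i$ such that
\[
U\subset W_i,\qquad \codim W_i\ge i,\qquad \deg\Theta_i\le3^{i-1}\delta .
\]
For $i=k+1$ this is a contradiction. We start from $\Theta_0=0$ and $W_0=\Gm^n$. Suppose that $\Theta_i$ and $W_i$ are given, with $i\le k$.

If $W_i\not\subset V$, as happens for $i=0$, we apply Lemma \ref{cut} to an equation of $V$ that does not vanish on $W_i$. The degree grows by at most $\delta$, so $\deg\Theta_{i+1}\le3^i\delta$.

If $W_i\subset V$, then $i\ge1$. Moreover $W_i$ is not a torsion coset, because it has positive dimension and contains an isolated torsion point of $V$. Apply Proposition \ref{interp} with $m=3^{i-1}\delta$. The product $g_1\cdots g_s$ has degree at most $4^n3^k\delta$ and vanishes at the torsion points of $U$. By our assumption it vanishes on $U$, and hence so does one factor $g_l$. Lemma \ref{cut}, applied to $g_l$, gives $\Theta_{i+1}$ and $W_{i+1}$, with $\deg\Theta_{i+1}\le m+2m=3^i\delta$.
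\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
We apply Lemma \ref{bez1} to $S=\Vt^0$. If $U\not\subset V$, we cut $U$ by an equation of $V$. Otherwise $\dim U\le d$, and we use Theorem \ref{descent}. So we can take $\theta_e=\delta$ for $e>d$ and $\theta_e=12^n\delta$ for $e\le d$. This gives $|S|\le12^{nd}\delta^n$, which is the case $j=0$. The other cases follow from Lemma \ref{slice}.
\end{proof}

The corollary follows by pulling back under an isogeny, as in \cite[Section 5]{Mar19}. We use a simplex of maximal volume in place of John's ellipsoid.

\begin{proof}[Proof of Corollary \ref{Acor}]
Choose a simplex with vertices in $\Delta\cap\ZZ^n$ whose volume $D/n!$ is maximal. Let $\beta_0,\dots,\beta_n$ be its barycentric coordinates. The affine functions $D\beta_i$ take integer values on $\ZZ^n$, and maximality gives $|\beta_i|\le1$ on $\Delta$. Since $\sum_{i=0}^n(1-\beta_i)=n$, the map $(D-D\beta_i)_{1\le i\le n}$ sends $\Delta\cap\ZZ^n$ to exponents of monomials of degree at most $nD$. Its linear part has determinant $\pm D^{n-1}$.

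We obtain an isogeny $\varphi$ of $\Gm^n$ of degree $D^{n-1}$ such that, for $f$ supported in $\Delta$, the function $f\circ\varphi$ is a Laurent monomial times a polynomial of degree at most $nD$. The maximal torsion cosets of dimension $j$ in $\varphi^{-1}(V)$ are the components of $\varphi^{-1}(\Vt^j)$. By B\'ezout's theorem and Theorem \ref{A},
\[
D^{n-1}\deg_\Delta(\Vt^j)\le(nD)^j\deg(\varphi^{-1}(\Vt^j))\le\binom nj12^{(n-j)(d-j)}(nD)^n .
\]
Finally, $D\le n!\vol_n(\Delta)$.
\end{proof}

\section{Zero estimates}\label{S5}

\subsection{Curves}
Reznick \cite[Theorem 1]{Rez03} bounded the number of $k$ for which the $k$-th powers of given polynomials are linearly dependent, by viewing their Wronskian as a polynomial in $k$. We need the following variant.

\begin{lemma}\label{wronsk}
Let $x_1,\dots,x_c,y_1,\dots,y_c$ be non-zero rational functions on an irreducible curve. Let $E$ be a complex vector space of rational functions of dimension $D$. Put $i$ and $i'$ in the same class if $x_i/x_{i'}$ is constant. Then all but at most $c(c+D)$ integers $k$ have the following property: if $a_i\in\CC$ and $\sum_ia_iy_ix_i^k\in E$, then $\sum_{i\in P}a_iy_ix_i^k=0$ for every class $P$ whose $x_i$ are not constant.
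\end{lemma}

\begin{proof}
We may drop the indices with $x_i$ constant and add the corresponding $y_i$ to $E$, since this does not increase $c+D$. For each class $P$, let $x_P$ be one of its functions $x_i$, and let $(y_{P,l})_l$ be a basis of the span of the $y_i$ with $i\in P$. It is enough to show that the $y_{P,l}x_P^k$, together with a basis of $E$, are linearly independent for all but $c(c+D)$ integers $k$.

Form the Wronskian of this family with respect to a non-zero derivation of the function field, and divide the column of $y_{P,l}x_P^k$ by $x_P^k$. The result is a polynomial in $k$ of degree at most $c(c+D)$, with coefficients in the function field. We must see that it is not zero.

Take $k$ irrational. Each $x_P$, and each $x_P/x_{P'}$ with $P\ne P'$, has a zero on the smooth projective model of the curve. So the multivalued functions $x_P^k$ have distinct non-trivial monodromy characters. Hence the family is linearly independent for this $k$, and its Wronskian is not zero.
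\end{proof}

\subsection{Linear relations in higher dimension}
For Theorem \ref{C} we need a bound that improves with the dimension. The count of initial forms in the next proof is adapted from the classical bound for the rank of a web \cite{CG78}.

\begin{proposition}\label{web}
Let $x_0=1,x_1,\dots,x_n,y_0,\dots,y_n$ be non-zero rational functions on an irreducible variety $Z$. Suppose that $\CC(x_1,\dots,x_n)$ has transcendence degree $d\ge1$. Then there are at most $7n^3/d^2$ integers $k$ that admit a relation
\begin{equation}\label{EQrel}
\sum_{i=0}^na_{k,i}\,y_ix_i^k=0,\qquad a_{k,i}\in\CC,
\end{equation}
in which no non-empty proper subsum is identically zero.
\end{proposition}

\begin{proof}
Fix a finite set $\mathcal K$ of such integers, with one relation for each.

\smallskip
1. \emph{Choice of a fibre.}
For $I\subset\{0,\dots,n\}$, let $\rk I$ be the rank of $(dx_i)_{i\in I}$ over $\CC(Z)$, and let $I^c$ be the complement of $I$. Among the $I$ with $\rk I<d$, choose one that minimizes
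\[
\rho=\frac{|I^c|}{d-\rk I}.
\]
Then $\rho\ge1$, and comparison with $\{0\}$ gives $\rho\le n/d$. For $J\subset I^c$ we have $|I^c|-|J|\ge\rho\,(d-\rk(I\cup J))$, that is,
\begin{equation}\label{EQstable}
|J|\le\rho\,(\rk(I\cup J)-\rk I).
\end{equation}
In particular $0\in I$, and $I^c$ is partitioned into the maximal sets $P$ with $\rk(I\cup P)=\rk I+1$. We call these sets \emph{blocks}. Each has at most $\rho$ elements.

Let $z\in Z$ be a general point. In particular $Z$ is smooth at $z$, the $x_i$ and $y_i$ are units there, every subfamily of the $dx_i$ has its generic rank at $z$, and no non-empty proper subsum of \eqref{EQrel} vanishes at $z$. Finitely many further open conditions on $z$ appear in step 2.

Let $Z'$ be the component through $z$ of the fibre of $(x_i)_{i\in I}$. It is smooth at $z$. Call its tangent space $T$, and let $\lambda_i$ be the restriction of $dx_i$ to $T$. For each block $P$ pick $i\in P$, and put $w_P=x_i-x_i(z)$ and $\lambda_P=\lambda_i\ne0$. By the constant rank theorem, the germs on $Z'$ of all $x_i$ with $i\in P$ lie in the ring $\CC\{w_P\}$ of convergent power series. We consider the following space of germs on $Z'$ at $z$:
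\[
\mathcal F_P=\sum_{i\in P}y_i\,\CC\{w_P\}.
\]

\smallskip
2. \emph{Initial forms.}
The initial form of a non-zero germ is a homogeneous polynomial on $T$. We claim that the initial form of any $\psi\in\mathcal F_P$ is killed by every product of $c=|P|$ derivatives along vectors of $\ker\lambda_P$.

Let $\partial_1,\dots,\partial_s$ be a basis of the derivations of $\CC(Z)/\CC$ that kill $x_i$ for all $i\in I\cup P$. As $z$ is general, they are regular at $z$, and their values there form a basis of $\ker\lambda_P$. Let $Y_l\subset\CC(Z)^c$ be the $\CC(Z)$-span of the images of $(y_i)_{i\in P}$ under the words of length at most $l$ in these derivations. We have $\dim Y_0=1$, and the $Y_l$ increase strictly until they become constant. So $Y_c=Y_{c-1}$.

Hence every word of length $c$ can be corrected by shorter words, with rational coefficients, to an operator that kills $y_i$ for all $i\in P$. We may assume that these finitely many coefficients are regular at $z$. The operator acts on germs on $Z'$ and is $\CC\{w_P\}$-linear, so it kills $\psi$. Taking the terms of degree $\ord(\psi)-c$ proves the claim.

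\smallskip
3. \emph{Relations between blocks.}
Suppose that $\sum_P\psi_P=0$, with $\psi_P\in\mathcal F_P$ not all zero. Let $j$ be the least of their orders at $z$. We claim that $j<\lfloor3\rho\rfloor$.

Let $\Psi_P$ be the part of degree $j$ of $\psi_P$. Then $\sum_P\Psi_P=0$, and $\Psi_Q\ne0$ for some block $Q$. Let $J\subset I^c\setminus Q$ be non-empty, and let $r\ge1$ be the rank of $(\lambda_i)_{i\in J}$ modulo $\lambda_Q$. By \eqref{EQstable}, we have $|J|\le\rho(r+1)\le qr$, where $q=\lceil2\rho\rceil$.

The Rado--Horn theorem \cite{Hor55} states that a finite family of vectors splits into $q$ independent subfamilies if every subfamily has at most $q$ times as many members as its rank. Thus $I^c\setminus Q$ splits into sets $J_1,\dots,J_q$, possibly empty, each independent modulo $\lambda_Q$. Choose $v_l\in T$ with $\lambda_Q(v_l)=1$ and $\lambda_i(v_l)=0$ for $i\in J_l$. A block $P\ne Q$ meets $|P|$ different sets $J_l$. By step 2, the operator $\partial_{v_1}\cdots\partial_{v_q}$ kills $\Psi_P$. Therefore it also kills $\Psi_Q$.

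Take linear coordinates $(w,w')$ on $T$ with $w=\lambda_Q$. By step 2, the degree $u$ of $\Psi_Q$ in $w'$ is at most $|Q|-1$. Write $w^{j-u}G(w')$ for the part of that degree. Each $\partial_{v_l}$ is the sum of $\partial_w$ and a derivative in $w'$. Taking the part of degree $u$ in $w'$, we get $\partial_w^q(w^{j-u})=0$. Hence $j\le q+|Q|-2<3\rho-1$, and the claim follows.

\smallskip
4. \emph{Conclusion.}
By step 3, the space of families $(\psi_P)$ with sum zero injects into
\[
\bigoplus_P\mathcal F_P\big/w_P^{\lfloor3\rho\rfloor}\mathcal F_P ,
\]
which has dimension at most $3\rho|I^c|$. So the families whose sum lies in the span of $(y_i)_{i\in I}$ form a space of dimension at most $3\rho|I^c|+|I|\le3\rho(n+1)$. The $x_i$ with $i\in I$ are constant on $Z'$. Hence, by \eqref{EQrel}, this space contains for each $k\in\mathcal K$ the family
\[
\psi_{k,P}=\sum_{i\in P}a_{k,i}\,y_ix_i^k .
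\]

Fix a block $P$, and an irreducible curve in $Z'$ through $z$ on which $w_P$ is not constant. No $x_i$ with $i\in P$ is constant on this curve, since $x_i-x_i(z)$ has order one in $\CC\{w_P\}$. The restrictions of the $\psi_{k,P}$ to the curve span a space $E$ of dimension at most $3\rho(n+1)$. None of them is zero, because $\psi_{k,P}(z)\ne0$. So every $k\in\mathcal K$ is an exception in Lemma \ref{wronsk}, and
\[
|\mathcal K|\le\rho\,(\rho+3\rho(n+1))\le7n\rho^2\le7n^3/d^2 .\qedhere
\]
\end{proof}

\subsection{Relations of higher degree}
For Theorem \ref{B} we use the following case of Philippon's multiplicity estimate \cite[Th\'eor\`eme 2.1]{Phi86}; see also Roy's account in \cite[Chapter 8]{Wal00}. Given an integer $\nu\ge1$ and a subtorus $H\subset\Gm^n$, let $\mathcal H(H)$ be $\nu^{\dim H}$ times the degree of $H$ in the Segre embedding of $(\PP^1)^n$. Thus $\mathcal H(\{1\})=1$ and $\mathcal H(\Gm^n)=n!\,\nu^n$.

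\begin{theorem}\label{phil}
Let $H\subset\Gm^n$ be a subtorus, $\mathcal T\subset\Lie H$ a linear subspace and $s\ge1$ an integer. Let $g$ be a polynomial of degree at most $\nu$ that is not identically zero on $H$. Suppose that the restriction of $g\circ\exp$ to $\mathcal T$ vanishes at $0$ to order greater than $ns$. Then there is a subtorus $H'\subsetneq H$ with
\[
\binom{s+c}{c}\mathcal H(H')\le\mathcal H(H),\qquad\text{where } c=\dim\mathcal T/(\mathcal T\cap\Lie H').
\]
\end{theorem}

\begin{proposition}\label{dense}
Let $Z\subset\Gm^n\times\Gm^n$ be irreducible of dimension $e\ge1$. Let $\mathcal A$ and $\mathcal B$ be sets of $L$ integers each. For $(a,b)\in\mathcal A\times\mathcal B$, let $f_{a,b}$ be a polynomial of degree at most $\delta$ such that $f_{a,b}(x^ay^b)$ vanishes on $Z$. Suppose that some point $(x,y)\in Z$ satisfies
\begin{equation}\label{EQiso}
x^ay^bH\not\subset Z(f_{a,b})
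\end{equation}
for all $(a,b)\in\mathcal A\times\mathcal B$ and all non-trivial subtori $H$. Then
\[
L\le(2n\delta)^{\min(10n/e,\,2\mu)},\qquad\text{where }\mu=\min(n,\delta).
\]
\end{proposition}

\begin{proof}
There are countably many subtori, and each condition \eqref{EQiso} is open. So we can choose a smooth point $z=(x,y)$ of $Z$ that satisfies all of them, and near which all the maps $Z\to(\Gm^n/H)^2$ have constant rank. We identify tangent spaces with subspaces of the Lie algebra by translation. Put $T_H=T_zZ\cap(\Lie H)^2$ and $e(H)=\dim T_H$.

\smallskip
1. \emph{Choice of a subtorus.}
Let $\nu=3n\delta$ and $R=\lfloor(n\nu)^{n/e}\rfloor+1$. Among the subtori that minimize $\mathcal H(H)R^{-e(H)}$, let $H$ have least dimension. This quantity is $1$ for the trivial subtorus and less than $1$ for $\Gm^n$, so $H$ is not trivial.

For $(a,b)\in\CC^2$, let $\mathcal T=\{av+bv'\mid(v,v')\in T_H\}$. For a subtorus $H'\subsetneq H$, let $c(H')$ be the dimension of the image of $\mathcal T$ in $\Lie(H/H')$. Take $(a,b)$ very general, so that every $c(H')$ is as large as possible. The image of $T_H$ in $\Lie(H/H')^2$ has dimension $e(H)-e(H')$, and each of its two projections has dimension at most $c(H')$. With $c=c(H')\le n$, the choice of $H$ therefore gives
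\[
\frac{\mathcal H(H)}{\mathcal H(H')}<R^{e(H)-e(H')}\le R^{2c}\le\binom{nR^2+c}{c}.
\]
By Theorem \ref{phil}, a polynomial of degree at most $\nu$ that is non-zero on $H$ vanishes along $\mathcal T$ to order at most $J=n^2R^2$.

\smallskip
2. \emph{A determinant.}
Near $z$, the set $Z\cap z(H\times H)$ is a manifold with tangent space $T_H$. Parametrize it by $w\mapsto z\cdot(\exp v(w),\exp v'(w))$, where $v$ and $v'$ take values in $\Lie H$ and vanish at $0$. Let $M_l$ be the set of characters of $H$ induced by monomials of degree at most $l$, and let $t_l=|M_l|$.

Now regard $a$ and $b$ as variables. Consider the matrix whose entry in row $\beta$, for $|\beta|\le J$, and column $\chi\in M_\nu$ is the coefficient of $w^\beta$ in
\[
\chi\big(\exp(a\,v(w)+b\,v'(w))\big).
\]
This entry is a polynomial in $(a,b)$ of degree at most $|\beta|$. Its part of degree $|\beta|$ is obtained by replacing $v$ and $v'$ with their linear parts. By step 1, the matrix of these parts has rank $t_\nu$. So the original matrix has a non-zero minor $\Pi(a,b)$ of size $t_\nu$, and $\deg\Pi\le Jt_\nu$.

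\smallskip
3. \emph{Its zeros.}
Let $(a,b)\in\mathcal A\times\mathcal B$. The function $h\mapsto f_{a,b}(x^ay^bh)$ on $H$ is a linear combination of $M_\delta$. It is non-zero by \eqref{EQiso}, and it vanishes at $\exp(av(w)+bv'(w))$ for all small $w$. Its products with the elements of $M_{\nu-\delta}$ give $t_{\nu-\delta}$ independent vectors in the kernel of the matrix. Hence $\Pi$ has multiplicity at least $t_{\nu-\delta}$ at $(a,b)$.

We check that $t_{\nu-\delta}\ge t_\nu/2$. The sequence $t_l$ is the Hilbert function of $\overline H\subset\PP^n$. So it counts the monomials of degree $l$ in $n+1$ variables outside an initial ideal. These monomials are closed under division. Count the pairs formed by such a monomial and a variable dividing it, weighted by the exponent of that variable. This gives $l\,t_l\le(l+n)\,t_{l-1}$. For $l\ge2n\delta$ we get $t_{l-1}\ge(1-\frac1{2\delta})t_l$, and the inequality follows.

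The multiplicities of a non-zero polynomial on an $L\times L$ grid add up to at most $L$ times its degree. This is the Schwartz--Zippel lemma with multiplicities \cite{DKSS13}. Thus $L^2t_\nu/2\le LJt_\nu$. Since $e\le2n$, we obtain
\[
L\le2n^2R^2\le8n^2(3n^2\delta)^{2n/e}\le(2n\delta)^{3+4n/e}\le(2n\delta)^{10n/e}.
\]

\smallskip
4. \emph{The second bound.}
By step 1, the characters in $M_\delta$ have distinct differentials on $\mathcal T$. By Vandermonde's determinant, no non-zero combination of them vanishes along $\mathcal T$ to order $t_\delta$. So step 2 also works with $M_\delta$ in place of $M_\nu$ and $t_\delta$ in place of $J$. It yields a non-zero polynomial of degree at most $t_\delta^2$, which vanishes on $\mathcal A\times\mathcal B$ as in step 3. Therefore $L\le t_\delta^2\le\binom{n+\delta}{n}^2\le(2n\delta)^{2\mu}$.
\end{proof}

\section{Proof of the bounds in large dimension}\label{S6}

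Throughout this section $V=Z(f)$.

\begin{proof}[Proof of Theorem \ref{B}]
Distribute the primes alternately into two sets $\mathcal P=\{2,5,11,\dots\}$ and $\mathcal Q=\{3,7,13,\dots\}$. Every torsion point factors uniquely as $\omega=\omega'\omega''$, where the order of $\omega'$ has all its prime factors in $\mathcal Q$ and the order of $\omega''$ has all its prime factors in $\mathcal P$. Let $S\subset\Gm^{2n}$ be the set of pairs $(\omega',\omega'')$ with $\omega\in\Vt^0$.

For $a\in\mathcal P$ and $b\in\mathcal Q$, let $u\in\Zhat^\times$ be equal to $a$ at the primes of $\mathcal Q$ and to $b$ at the primes of $\mathcal P$. Put $f_{a,b}=\sigma_u(f)$. For $(\omega',\omega'')\in S$, the point $(\omega')^a(\omega'')^b=\sigma_u(\omega)$ is an isolated torsion point of $Z(f_{a,b})$. So $f_{a,b}(x^ay^b)$ vanishes on $S$, and every point of $S$ satisfies \eqref{EQiso}.

Let $Z$ be irreducible of dimension $e\ge1$, and suppose that it meets $S$. Let $L_e$ be the bound of Proposition \ref{dense}, and note that $L_e\ge(2n\delta)^2\ge4$. By that proposition, $f_{a,b}(x^ay^b)$ is non-zero on $Z$ for some $a$ and $b$ among the first $\lfloor L_e\rfloor+1$ elements of $\mathcal P$ and $\mathcal Q$. The $l$-th prime is at most $l^2$ for $l\ge2$, so $a,b\le(2L_e+2)^2\le L_e^4$. Hence this polynomial has degree at most $2\delta L_e^4\le L_e^5$.

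Lemma \ref{bez1} gives $|S|\le(L_1\cdots L_{2n})^5$. It remains to note that
\[
\sum_{e=1}^{2n}\min\Big(\frac{10n}{e},2\mu\Big)\le\int_0^{n/\mu}2\mu\,ds+\int_{n/\mu}^{2n}\frac{10n}{s}\,ds=2n+10n\log(2\mu),
\]
which is at most $13n\log(2\mu)$.
\end{proof}

For the last two theorems we use conjugates of the form $yx^k$, so that the equations are linear in $y$. The next lemma supplies the exponents.

\begin{lemma}\label{expo}
There is an absolute constant $C_0\ge1$ with the following property. For every integer $R\ge2$ there are $\alpha\in\Zhat$ and integers $0\le k_1<\dots<k_R$ such that $\alpha+k_l\in\Zhat^\times$ and $k_l\le C_0\,l\log R$ for all $l$.
\end{lemma}

\begin{proof}
For $Y\ge2$, let $Q$ be the product of the primes $p\le Y$, and let $\theta=\prod_{p\le Y}(1-1/p)$. By Mertens' theorem, $1/\theta=O(\log Y)$. So we can take for $Y$ a fixed power of $R$ such that $1+R/\theta\le Y$.

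The function
\[
a\longmapsto|\{1\le b<a\mid\gcd(b,Q)=1\}|-\theta a
\]
on the positive integers has period $Q$. Let $a$ be a point where it is minimal. Then, for every integer $X\ge1$, the interval $[a,a+X)$ contains at least $\theta X$ integers prime to $Q$. Let $a+k_l$ be the $l$-th integer prime to $Q$ in $[a,\infty)$. Taking $X=\lceil l/\theta\rceil$, we get $k_l\le l/\theta$.

Let $\alpha$ be equal to $a$ at the primes $p\le Y$, and to $1$ at the others. Since $1\le1+k_l\le Y$ for $l\le R$, the element $\alpha+k_l$ is a unit at every prime.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
The lower bound is proved in Section \ref{S7}. Let $f=\sum_{i=0}^nc_ix_i$, and put $x_0=y_0=1$. Apply Lemma \ref{expo} with $R=8n^3$, and let
\[
S=\{(\omega,\omega^\alpha)\mid\omega\in\Vt^0\},\qquad
F_l(x,y)=\sum_{i=0}^n\sigma_{\alpha+k_l}(c_i)\,y_ix_i^{k_l}.
\]
At $(\omega,\omega^\alpha)$, the terms of $F_l$ are the images of the $c_i\omega_i$ under $\sigma_{\alpha+k_l}$. So $F_l$ vanishes at each point of $S$, and none of its non-empty proper subsums does.

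Let $Z$ be irreducible and meet $S$, and suppose that its projection to the first factor has dimension $d\ge1$. By Proposition \ref{web}, some $F_l$ with $l\le8n^3/d^2$ is non-zero on $Z$. Thus Lemma \ref{bez2} applies with $t=n$ and $K_d=\lfloor24\,C_0\,n^3d^{-2}\log2n\rfloor$. Using $n!\ge(n/\mathrm e)^n$, we find
\[
|S|\le\binom{2n}{n}\frac{(24\,C_0\,n^3\log2n)^n}{n!^2}\le(96\,\mathrm e^2C_0\,n\log2n)^n .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
Write $f=\sum_{i=1}^tc_ix^{m_i}$. Apply Lemma \ref{expo} with $R=t^2+1$. Let $S\subset\Gm^n\times\Gm^t$ be the set of points $(\omega,(\omega^{\alpha m_i})_i)$ with $\omega\in\Vt^0$. As above, the polynomials
\[
F_l(x,y)=\sum_{i=1}^t\sigma_{\alpha+k_l}(c_i)\,y_i\,x^{k_lm_i},\qquad 1\le l\le R,
\]
vanish on $S$.

Let $Z$ be irreducible and contain the point of $S$ attached to some $\omega$, and suppose that $x$ is not constant on $Z$. We claim that some $F_l$ is non-zero on $Z$. Assume the contrary. Choose $z\in Z$ such that every subsum of an $F_l$ that vanishes at $z$ vanishes on $Z$. Take an irreducible curve in $Z$ through $z$ on which $x$ is not constant. The $m\in\ZZ^n$ such that $x^m$ is constant on this curve form a proper saturated subgroup $\Lambda$.

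Apply Lemma \ref{wronsk} to the functions $x^{m_i}$ and $y_i$, with $E=0$. We find an $l$ such that, for each coset of $\Lambda$ other than $\Lambda$, the subsum of $F_l$ over the $m_i$ in that coset vanishes on the curve. As $F_l$ vanishes, the same holds for $\Lambda$ itself. These subsums vanish at $z$, hence on $Z$, and hence at the point attached to $\omega$. So the corresponding subsums of $\sum c_i\omega^{m_i}$ are zero. Then $V$ contains $\omega H$, where $H$ is the non-trivial subtorus defined by $x^m=1$ for $m\in\Lambda$. This is impossible because $\omega$ is isolated, and the claim follows.

Lemma \ref{bez2} now applies with every $K_d$ equal to $\lfloor C_0R\log R\rfloor\,\delta$. Since $\binom{n+t}{n}\le(t+1)^n$, the theorem follows.
\end{proof}

\section{Example}\label{S7}

We close with the lower bound $N(n,\delta)\ge n!\,\delta^n$, by a variant of the example in \cite[Section 6]{Mar19}. Take distinct roots of unity $\zeta_1,\dots,\zeta_n$ with positive real part, and let $V_\delta$ be the hypersurface
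\[
x_1^\delta+\dots+x_n^\delta=\zeta_1+\dots+\zeta_n .
\]
Every non-empty sum of the $\zeta_i$ has positive real part. So the $n!$ permutations of $(\zeta_1,\dots,\zeta_n)$ are isolated torsion points of $V_1$. Their $n!\,\delta^n$ preimages under $x\mapsto x^\delta$ are isolated torsion points of $V_\delta$.

The equation has only $n+1$ monomials. Hence the factor $n^{O(n)}$ that Theorem \ref{D} gives for $t\le n^{O(1)}$ is optimal, apart from the constant in the exponent.

\end{document}
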